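\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Pb}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\X}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\Sh}{\mathcal S}
\newcommand{\PP}{\mathcal P}
\newcommand{\Res}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}

\title{The dimension of polydisperse random sequential adsorption
and its Apollonian limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Balls whose radii have density proportional to $r^{\alpha-1}$ are thrown one
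at a time into $\R^d$, and each is kept if it overlaps none of those kept
before. We prove asymptotic formulae for the mean number of balls of radius at
least $r$ and for the mean uncovered volume. Both are governed by one exponent
$D\in(d-1,d)$, which is the almost sure Hausdorff dimension of the residual
set. In the plane we prove that $D$ tends to the dimension $1.30568\ldots$ of
the Apollonian gasket as $\alpha\to\infty$. This confirms predictions of
Brilliantov, Andrienko, Krapivsky and Kurths (1996).
\end{abstract}

\tableofcontents

\section{Introduction}

Fix an integer $d\ge2$ and a real number $\alpha>0$, and put $\g=d+\alpha$.
On the set of open balls $B=B(x,r)\subset\R^d$ consider the measure
\begin{equation}\label{eq:mu}
d\mu(B)=\kappa\,r^{\alpha-1}\,dr\,dx,\qquad
\kappa\,|B(0,1)|=\frac{\alpha(\alpha+1)\cdots(\alpha+d)}{d!}.
\end{equation}
The constant $\kappa$ only sets the unit of time. It is chosen so that the
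balls contained in a given ball of radius $\rho$ have measure $\rho^\g$.

Let $\Pi$ be a Poisson process of pairs $(B,t)$, $t>0$, with intensity
$d\mu\,dt$. Its points are called \emph{trials}. Given an open set $\Omega$, a
trial is \emph{accepted} if its ball has radius at most $1$, lies in $\Omega$,
and meets no ball accepted earlier. This is \emph{polydisperse random
sequential adsorption}. The \emph{residual set} $\Res$ consists of the points
of $\Omega$ that are never covered.

We assume either that $\Omega=\R^d$, or that $\Omega$ is nonempty and bounded
and the $\e$-neighborhood of its boundary has volume $O(\e)$. Let $\Omega_*$ be
the unit cube in the first case and $\Omega$ in the second. We study the number
$N(r)$ of accepted balls with center in $\Omega_*$ and radius at least $r$, and
the volume $\Phi(t)$ of the part of $\Omega_*$ that is uncovered at time $t$.

The classical space-filling packing is the Apollonian one. It starts from the
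curvilinear triangle between three mutually tangent discs, inscribes a disc,
and continues in the three triangles that result. The following is proved in
\cite{Boyd71,Boyd73a,Boyd73b}.

\begin{thm}[Boyd]\label{thm:boyd}
There is a constant $S\in(1.300,1.315)$ such that, in the Apollonian packing of
any bounded curvilinear triangle, the sum of the $s$-th powers of the radii
converges for $s>S$ and diverges for $s<S$. One side of the triangle may be
straight. The residual set of the packing has Hausdorff dimension $S$.
\end{thm}

Its value is $S=1.30568\ldots$ \cite{McMullen}.

The adsorption process was solved on the line by Krapivsky \cite{Krapivsky}.
There the gaps evolve independently. For $d\ge2$ the accepted balls never
touch, so the free space does not split into independent pieces. Brilliantov,
Andrienko, Krapivsky and Kurths \cite{BAKK96,BAKK98} studied this case by means
of a scaling hypothesis, a mean-field theory and simulations. They predicted
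that
\begin{enumerate}
\item the residual set is a fractal, and its dimension $D$ is also the exponent
in a power law for the radii;
\item the uncovered volume decays like $t^{-z}$, where $z=(d-D)/(d+\alpha)$;
\item in the plane the packing becomes Apollonian as $\alpha\to\infty$, so that
$D$ passes from $2$ to $S$ as $\alpha$ goes from $0$ to $\infty$.
\end{enumerate}
The ordering in the third prediction was disputed by Hassan \cite{Hassan} on
the basis of one-dimensional models. To our knowledge, even the existence of
the exponent had not been proved for any $d\ge2$. We prove the following two
theorems.

\begin{thm}\label{thm:main}
There is a number $D=D(d,\alpha)\in(d-1,d)$, independent of $\Omega$, and there
are positive constants $c_1,c_2$ depending on $d,\alpha,\Omega$, such that
\[
\E N(r)\sim c_1r^{-D}\quad(r\to0),\qquad
\E\Phi(t)\sim c_2t^{-(d-D)/(d+\alpha)}\quad(t\to\infty).
\]
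Almost surely $\Res$ has Hausdorff dimension $D$.
\end{thm}

\begin{thm}\label{thm:limit}
For every $d\ge2$ one has $D(d,\alpha)\to d$ as $\alpha\to0$. In the plane,
\[
\lim_{\alpha\to\infty}D(2,\alpha)=S.
\]
\end{thm}

\begin{rem}
When $\alpha$ is large, the discs in a fixed range of sizes arrive almost in
decreasing order, and this is what suggests the Apollonian packing. The
dimension, however, is defined by first letting the size tend to $0$. For each
fixed $\alpha$ there are discs that arrive out of order at all small scales, and
every Apollonian cusp is replaced by an open channel. Theorem \ref{thm:limit}
says that the two limits can nevertheless be exchanged.
\end{rem}

\begin{rem}
We obtain no rate of convergence as $\alpha\to\infty$, and we do not prove that
$D$ is monotone in $\alpha$.
\end{rem}

To prove Theorem \ref{thm:main} we follow the radius of the largest free ball
centered at a fixed point. This radius may stay constant for a long time, so we
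observe it only when it drops below a given level. The worst-case probability
of reaching a small level is then supermultiplicative. The main step is to show
that the best and worst cases are comparable.

For Theorem \ref{thm:limit} we compare the process, over a bounded range of
scales, with a greedy packing. We use Euler's formula to show that, whatever the
obstacles, a greedy packing has only $O(r^{-1}\log(1/r))$ discs of radius about
$r$ outside Apollonian triangles.

\subsection{Connection to other packing and counting problems}

For balls of one size, the rigorous theory of sequential adsorption in higher
dimensions was developed by Penrose \cite{Penrose}. As in that work, we control
dependence through chains of overlapping trials. Larman \cite{Larman} showed
that the residual set of any packing of a square by discs has dimension greater
than $1$. For the Apollonian packing, the counterpart of our formula for $N(r)$
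is due to Kontorovich and Oh \cite{KO}.

Several of our devices have precedents. Summing a whole chain of discs in a
cusp as a single step goes back to Boyd \cite{Boyd71}. Acceleration of this kind
is combined with renewal by Gamburd, Magee and Ronan \cite{GMR}, who also
compare a count with a simpler model count. The scheme of first proving bounds
up to constants and then coupling is familiar from Lawler's work on Brownian
intersection exponents \cite{Lawler}.

\subsection{Paper organization}

Section \ref{sec:basic} sets up the process for a general initial condition.
Section \ref{sec:convert} deduces Theorem \ref{thm:main} and the limit
$\alpha\to0$ from two propositions about a single point. These are proved in
Section \ref{sec:onepoint}. Section \ref{sec:limit} obtains the limit
$\alpha\to\infty$ from Proposition \ref{prop:greedy}, a deterministic bound for
greedy packings, whose proof occupies Section \ref{sec:greedy}.

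\subsection{Notation}

We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ if
$A\ll B\ll A$. The letters $c,C$ denote positive constants whose values may
change. In Sections \ref{sec:basic}--\ref{sec:onepoint} constants may depend on
$d$ and $\alpha$. In Sections \ref{sec:limit} and \ref{sec:greedy} they do not
depend on $\alpha$. Further dependence is shown by subscripts. The
$\sigma$-algebra generated by the trials up to time $t$ is $\F_t$. We often
identify a trial with its ball.

\section{States and clearance}\label{sec:basic}

\subsection{Basic properties of the process}

A \emph{state} is a pair $\xi=(U,R)$, where $U\subset\R^d$ is open and
$0<R<\infty$ is the \emph{cutoff}. A ball is \emph{available} if it lies in $U$
and has radius at most $R$. A trial is accepted if it is available when it
arrives, and its closure is then removed from $U$. This defines\footnote{The
fate of a trial depends only on chains of overlapping trials of radius at most
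$R$ with decreasing times. The expected number of such chains of length $n$
from a given ball at time $t$ is at most $(C_Rt)^n/n!$.} a strong Markov process
$\xi_t=(U_t,R)$, with law $\Pb_\xi$. The process of the Introduction starts from
$(\Omega,1)$. Multiplying lengths by $\rho$ and times by $\rho^{-\g}$ preserves
the law of $\Pi$. We refer to this as \emph{scaling}.

Once a trial has arrived, no ball containing it is available. This is clear if
the trial was accepted, and otherwise the trial itself was already unavailable.
Hence a ball $B$ of radius $r$ satisfies
\begin{equation}\label{eq:avail}
\Pb_\xi(B\text{ is available at time }t\mid\F_s)\le e^{-(t-s)r^\g},
\qquad 0\le s\le t.
\end{equation}
By the Mecke formula \cite[Chapter 4]{LP}, the accepted trials have intensity
\begin{equation}\label{eq:mecke}
\Pb_\xi(B\text{ is available at time }t)\,d\mu(B)\,dt.
\end{equation}
The same holds with any further condition on the process before time $t$
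inserted in the probability. We shall also use that the centers of the balls of
radius $r$ whose boundary meets $\overline B(0,y)$ fill a volume
$O(y(r+y)^{d-1})$.

The \emph{clearance} of a state is
\[
\delta(\xi)=\min\big(R,\operatorname{dist}(0,\R^d\setminus U)\big).
\]
The process $\delta_t=\delta(\xi_t)$ is nonincreasing and has finitely many
jumps in bounded time. Almost surely, a point $0\in U$ is uncovered exactly as
long as $\delta_t>0$. When $\delta(\xi)>0$, let $\Delta_t$ be the smallest
positive value of the clearance up to time $t$, and let $\Delta=\lim\Delta_t$.
By \eqref{eq:avail} the clearance leaves $(r,\infty)$ in finite time. So
$\{\Delta\le r\}$ is the event that it visits $(0,r]$.

Let $\X$ be the set of states of clearance $1$.

\begin{lem}\label{lem:basic}
The following hold uniformly for $\xi\in\X$.
\begin{enumerate}
\item[(a)] For $t>0$ and $0<y<1$, $\Pb_\xi(\Delta_t\le y)\ll yt^{1/\g}$.
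\item[(b)] For each $T>0$, $\Pb_\xi(\delta_T=1)\gg_T1$.
\item[(c)] On the balls contained in $B(0,1)$, the law of the first accepted
ball to meet $B(0,1)$ is at least $c\mu$.
\item[(d)] For $0<y\le1$, the probability that the clearance jumps from above
$1/2$ into $(0,y]$ is $O(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y\le t^{-1/\g}$. By \eqref{eq:avail} and \eqref{eq:mecke}, the expected
number of balls accepted by time $t$ whose boundary meets $\overline B(0,y)$ is
\[
\ll\int_0^\infty y(r+y)^{d-1}r^{\alpha-1}\min(t,r^{-\g})\,dr\ll yt^{1/\g}.
\]
This gives (a), which is trivial for $y>t^{-1/\g}$.

No available ball contains $\overline B(0,1)$. So the case $y=1$ of the same
bound gives $\Pb_\xi(\delta_{t_0}=1)\ge1/2$ for a constant $t_0>0$. Iterating
proves (b). By \eqref{eq:mecke}, the law in (c) has density
$\int_0^\infty\Pb_\xi(\delta_t=1)\,dt\ge t_0/2$ with respect to $\mu$.

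A ball causing the jump in (d) arrives while both it and $B(0,1/2)$ are
available. The expected number of such balls is
\[
\ll\int_0^\infty y(r+y)^{d-1}r^{\alpha-1}\max(r,1/2)^{-\g}\,dr\ll y.\qedhere
\]
\end{proof}

\subsection{Cells}

A ball $B(x,\rho)$ is a \emph{cell} of a state if it is available and no
available ball of radius at least $2\rho$ meets it. Let $\CC$ be the set of
states in which $B(0,1)$ is available and no available ball of radius at least
$4$ meets it. Such states have clearance in $[1,4)$.

\begin{lem}\label{lem:cell}
For every state $\xi$,
\[
\Pb_\xi(B(0,1)\text{ is a cell at time }1)\gg
\Pb_\xi(B(0,2)\text{ is available at time }1).
\]
\end{lem}

\begin{proof}
Call a trial \emph{inner} if it lies in $B(0,2)$. Let $A$ be the event that
$B(0,2)$ is available at time $1$ in the process run without the inner trials.
It contains the event on the right and is independent of the inner trials. On
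$A$, restoring the inner trials changes the fate of no other trial up to time
$1$.

With positive probability the inner trials up to time $1$ all miss $B(0,1)$,
and every ball $B(x,1/2)$ with $|x|=3/2$ contains one of them. Any ball of
radius at least $2$ that meets $B(0,1)$ contains such a ball $B(x,1/2)$. So
this event and $A$ together make $B(0,1)$ a cell.
\end{proof}

\section{Converting the one-point estimates to the count}\label{sec:convert}

Put
\[
L_\xi(r)=r^\g\int_0^\infty\Pb_\xi(B(0,r)\text{ is available at time }t)\,dt,
\qquad p_\xi(t)=\Pb_\xi(\delta_t>0).
\]
Then $L_\xi(r)\le1$, and $L_\xi(r)=0$ for $r>\delta(\xi)$. The next two
propositions are proved in Section \ref{sec:onepoint}.

\begin{prop}\label{prop:onepoint}
There is $\theta\in(0,1)$ such that, uniformly over all states and all
$0<r\le\delta(\xi)$,
\[
L_\xi(r)\asymp p_\xi(r^{-\g})\asymp(r/\delta(\xi))^\theta.
\]
For each fixed $\xi$ of positive clearance, $r^{-\theta}L_\xi(r)$ and
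$r^{-\theta}p_\xi(r^{-\g})$ converge as $r\to0$.
\end{prop}

\begin{prop}\label{prop:local}
For arbitrarily small $\rho$ there is an event $Z_\rho$ with
$\Pb(Z_\rho)\gg\rho^\theta$ and the following properties. It depends only on
the trials that meet $B(0,1)$, have radius less than $4$, and arrive by time
$\rho^{-\g}$. On $Z_\rho$, the ball $B(0,\rho)$ is a cell at time $\rho^{-\g}$
for every initial state in $\CC$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} given Propositions
\ref{prop:onepoint} and \ref{prop:local}]
Put $D=d-\theta$, and let $\xi(x)=(\Omega-x,1)$.

\emph{The asymptotic formulae.} By \eqref{eq:mecke}, the centers and radii of
the accepted balls have intensity
\begin{equation}\label{eq:intensity}
\kappa\,\rho^{-d-1}L_{\xi(x)}(\rho)\,d\rho\,dx.
\end{equation}
Also $\E\Phi(t)=\int_{\Omega_*}p_{\xi(x)}(t)\,dx$. Since $\theta<1$, our
assumption on $\partial\Omega$ makes $\delta(\xi(x))^{-\theta}$ integrable on
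$\Omega_*$. Both formulae now follow from Proposition \ref{prop:onepoint} by
dominated convergence.

\emph{The upper bound for the dimension.} Let $x$ lie in a compact set
$\Omega'\subset\Omega$. Almost surely $x$ is eventually covered. If it is
within $r$ of $\Res$, then it is within $r$ of the boundary of the ball that
covers it. By \eqref{eq:intensity} this has probability
\[
\ll_{\Omega'}\int_0^1\min(\rho^d,r\rho^{d-1})\,\rho^{\theta-d-1}\,d\rho
\ll r^\theta.
\]
So the expected number of grid cubes of side $r$ that meet $\Res$ in a given
compact subset of $\Omega$ is $O(r^{-D})$. By Fatou's lemma, $\dim\Res\le D$
almost surely.

\emph{The lower bound.} Fix $0<s<D$, and take $\rho$ small as in Proposition
\ref{prop:local}. Suppose that $B(0,2)$ is a cell. Seen from any point
$x\in20\rho\Z^d\cap B(0,1)$, the state lies in $\CC$. Call $B(x,\rho)$ a
\emph{child} if the translate of $Z_\rho$ to $x$ occurs. The children are cells
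at time $\rho^{-\g}$. Their mean number is $\gg\rho^{-D}$, and so exceeds
$(2/\rho)^s$ for small $\rho$.

Repeat this construction in each child after scaling. The trials used by a cell
lie in the concentric ball of five times its radius. These balls are disjoint
within a generation, and different generations use disjoint intervals of time.
We therefore obtain a supercritical Galton--Watson tree with bounded offspring.
Each infinite branch determines a point of $\Res$. The resulting map is
bi-Lipschitz if branches that split at generation $n$ are given distance
$(\rho/2)^n$.

By Hawkes' theorem \cite{Hawkes}, the set of infinite branches of such a tree
has dimension $\log m/\log(2/\rho)$ almost surely on survival, where $m$ is the
mean offspring. Thus, starting from a cell, $\dim\Res\ge s$ with probability at
least $c_s>0$.

The set $U_t$ is never empty, since $\Omega$ is not a locally finite union of
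disjoint closed balls. By Lemma \ref{lem:basic}(b), Lemma \ref{lem:cell} and
scaling, a cell forms around any given point of $U_t$ with conditional
probability $\gg1$. Hence $\Pb(\dim\Res\ge s\mid\F_t)\gg_s1$ for all $t$.
L\'evy's zero-one law gives $\dim\Res\ge s$ almost surely.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:limit}]
Take $\xi=(\R^d,1)$ and write $p=p_\xi$. Then $p(t)\sim ct^{-z}$ with
$z=\theta/\g<1$. By \eqref{eq:avail} and \eqref{eq:mecke},
\[
p(t)\le\int_t^\infty p(u/2)\int_{B\ni0}e^{-ur^\g/2}\,d\mu(B)\,du
=\frac{2\kappa|B(0,1)|}{\g}\int_t^\infty p(u/2)\,\frac{du}u.
\]
Letting $t\to\infty$ gives $\theta\le2^{1+z}\kappa|B(0,1)|\le4\kappa|B(0,1)|$.
By \eqref{eq:mu} this tends to $0$ with $\alpha$.
\end{proof}

\section{The one-point estimates}\label{sec:onepoint}

\subsection{The exponent}

Define
\[
h(r)=\inf_{\xi\in\X}\Pb_\xi(\Delta\le r),\qquad
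H(r)=\sup_{\xi\in\X}\Pb_\xi(\Delta\le r).
\]
Both functions are nondecreasing and equal $1$ for $r\ge1$. By scaling, a state
of clearance $y$ satisfies $h(r/y)\le\Pb_\xi(\Delta\le r)\le H(r/y)$.

Stopping when the clearance enters $(0,r]$ gives $h(rr')\ge h(r)h(r')$ for
$r,r'\le1$. By Lemma \ref{lem:basic}(c), the law of the clearance after its
first jump dominates a multiple of Lebesgue measure on $(0,1/2)$. Therefore
\[
h(r)\ge c\int_0^{1/2}h(r/y)\,dy.
\]
This gives first $h(r)\gg r$ and then, on substituting back,
$h(r)\gg r\log(1/r)$ for small $r$. Fekete's lemma now shows that
\begin{equation}\label{eq:theta}
\theta=\lim_{r\to0}\frac{\log h(r)}{\log r}
\end{equation}
exists, that $0\le\theta<1$, and that $h(r)\le r^\theta$.

Put $M(r)=\sup_{u\ge r}H(u)u^{-\theta}$, which is finite. We claim that for
$\xi\in\X$, $t\ge1$ and $F\in\F_t$,
\begin{equation}\label{eq:rare}
\Pb_\xi(F\cap\{\Delta\le r\})\ll M(r)\,r^\theta\,t^{\theta/\g}\,
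\Pb(F)^{1-\theta}.
\end{equation}
Indeed, whether or not the origin is covered by time $t$,
\[
\Pb_\xi(\Delta\le r\mid\F_t)\le H(r/\Delta_t)\le M(r)(r/\Delta_t)^\theta.
\]
By Lemma \ref{lem:basic}(a),
$\E[\Delta_t^{-\theta};F]\le\int_0^{\Pb(F)}(Ct^{1/\g}/u)^\theta\,du$, and
\eqref{eq:rare} follows.

\subsection{Shielding}

Let $I_0=(0,1]$. For $j\ge1$ put
\[
I_j=(2^{j-1},2^j],\qquad r_j=j2^{-j/\g},\qquad n_j=\lceil j^{\g+1}\rceil.
\]
For $j\ge2$, let $G_j$ be the event that the trials contained in $B(0,1)$ with
times in $I_j$ satisfy the following two conditions.
\begin{enumerate}
\item[(G1)] Every ball of radius $r_j$ in $B(0,1)$ contains one of them.
\item[(G2)] There is no sequence of $n_j$ of them, with increasing times and
radii less than $r_{j-1}$, in which each meets the next.
\end{enumerate}
Using a net of balls of radius $r_j/2$, we see that (G1) fails with probability
$\ll r_j^{-d}\exp(-2^{-\g-1}j^\g)$. The expected number of sequences in (G2) is
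at most $2^j(Cj^\g)^{n_j-1}/n_j!$. Since $\g>2$,
\begin{equation}\label{eq:Gj}
\Pb(G_j^c)\ll e^{-j^2}.
\end{equation}

Let $0<w<1/2$, and let $J$ be so large that $\sum_{j>J}2n_jr_{j-1}<w/2$.

\begin{lem}\label{lem:agree}
Consider two processes with cutoffs at least $1$ that use the same trials after
time $2^J$. Suppose that at time $2^J$ their sets $U_t\cap B(0,w)$ agree and
contain no ball of radius $r_J$. If $G_j$ holds for $J<j\le m$, then their sets
$U_t\cap B(0,w/2)$ agree for $2^J\le t\le2^m$.
\end{lem}

\begin{proof}
Put $w_J=w$ and $w_j=w_{j-1}-2n_jr_{j-1}$. Assume inductively that at time
$2^{j-1}$ the processes agree in $B(0,w_{j-1})$ and have no available ball of
radius $r=r_{j-1}$ there. Every point of a ball of radius at least $r$ lies in
a sub-ball of radius $r$. So from then on, in either process, every available
ball that meets $B(0,w_{j-1}-2r)$ has radius less than $r$.

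Suppose that at some time in $I_j$ a ball $B_0\subset B(0,w_j)$ is available in
exactly one process. Then it meets a trial $B_1$ that has been accepted during
$I_j$ in exactly one process. This trial has radius less than $r$, lies in
$B(0,w_j+2r)$, and was available in exactly one process just before it arrived.
Repeating the argument produces trials $B_1,\ldots,B_{n_j}$ with decreasing
times, contrary to (G2). So the processes agree in $B(0,w_j)$ throughout $I_j$.
Condition (G1) completes the induction.
\end{proof}

The \emph{reference process} starts from $\xi^\circ=(B(0,1),1)$. If $A$ is a
property of the path $(U_t\cap B(0,w/2))_{t\ge0}$, we write $A^\circ$ for the
event that the reference process has it. For $J\le m\le\infty$ let $\Sh_m$ be
the event that
\begin{enumerate}
\item[(S1)] up to time $2^J$, every trial of radius less than $4$ that meets
$B(0,1)$ is contained in it;
\item[(S2)] at time $2^J$ the reference process has no available ball of radius
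$r_J$ in $B(0,w)$;
\item[(S3)] $G_j$ holds for $J<j\le m$.
\end{enumerate}
By (S1) and Lemma \ref{lem:agree},
\begin{equation}\label{eq:shield}
\begin{gathered}
\text{on $\Sh_m$, every process started in $\CC$ agrees with}\\
\text{the reference process in $B(0,w/2)$ up to time $2^m$.}
\end{gathered}
\end{equation}
The next lemma shows that imposing $\Sh_\infty$ costs only a constant factor,
even for events of very small probability.

\begin{lem}\label{lem:compare}
For every $\e>0$ one can choose $w$, $J$ and $C_\e$ so that the following
holds. If $\xi\in\X$, $r<w/2$, and $A\subset\{\Delta\le r\}$ is a property of
the path $(U_t\cap B(0,w/2))_{t\ge0}$, then
\[
\Pb_\xi(A)\le C_\e\,\Pb(\Sh_\infty\cap A^\circ)+\e M(r)r^\theta.
\]
\end{lem}

\begin{proof}
Let $F_j$ be the event that a ball of radius at least $1/4$ whose boundary
meets $\overline B(0,w)$ is accepted during $I_j$. By \eqref{eq:avail} and
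\eqref{eq:mecke}, $\Pb_\xi(F_j)\ll w\exp(-c2^j)$. Let $F$ be the union of the
$F_j$ for $j\ge0$ and the $G_j^c$ for $j\ge J$. By \eqref{eq:rare} and
\eqref{eq:Gj},
\[
\Pb_\xi(A\cap F)\ll M(r)r^\theta
\Big(w^{1-\theta}+\sum_{j\ge J}2^{j\theta/\g}e^{-(1-\theta)j^2}\Big).
\]
Choose $w$ and then $J$ so that this probability is at most
$\e M(r)r^\theta$.

Suppose that $A\setminus F$ occurs. No accepted ball contains
$\overline B(0,w)$, since that would force $\Delta>w$. Hence every accepted
ball that meets $B(0,w)$ has radius less than $1/4$, and so lies in $B(0,1)$.

Let $\mathcal D$ be the set of pairs $(B,t)$ such that $t\le2^J$ and $B$ has
radius less than $4$ and meets $B(0,1)$. It has finite measure $\Lambda$. Form
$\Pi'$ by deleting all trials in $\mathcal D$ except the accepted ones that
meet $B(0,w)$. The retained balls are disjoint, so the reference process driven
by $\Pi'$ accepts them all. Up to time $2^J$ it therefore agrees in $B(0,w)$
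with the process driven by $\Pi$ from $\xi$. Since $\Pi\in G_j$ for all
$j\ge J$, we have $\Pi'\in\Sh_\infty$. By Lemma \ref{lem:agree} we also have
$\Pi'\in A^\circ$.

For any event $E$, the multivariate Mecke formula shows that the expected
number of subsets of $\Pi\cap\mathcal D$ whose deletion leaves a configuration
in $E$ is $e^\Lambda\Pb(E)$. Hence
$\Pb_\xi(A\setminus F)\le e^\Lambda\Pb(\Sh_\infty\cap A^\circ)$.
\end{proof}

\subsection{Bounds up to constants}

From any state in $\X$, the ball $B(0,1/2)$ is a cell at time $2^\g$ with
probability $\gg1$, by Lemma \ref{lem:basic}(b) and Lemma \ref{lem:cell}.
Scaling and \eqref{eq:shield} then give
$h(r)\ge h(r/2)\gg\Pb(\Sh_\infty\cap\{\Delta\le r\}^\circ)$ for $r<w/2$. So
Lemma \ref{lem:compare} yields
\begin{equation}\label{eq:Hh}
H(r)\le C_\e h(r)+\e M(r)r^\theta\qquad(r<w/2).
\end{equation}
Take $\e=1/2$ and use $h(r)\le r^\theta$. We get $M(r)\le C+M(r)/2$, so $M$ is
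bounded. Thus $H(r)\ll r^\theta$.

For the lower bound, let $r_*=2^{-m}$ with $m\ge1$, and let $Y$ be the first
value of the clearance in $[0,r_*]$. The jump to $Y$ starts in
$(2^{-k-1},2^{-k}]$ for some $0\le k<m$. Apply Lemma \ref{lem:basic}(d) at the
first visit to this interval. For $\xi\in\X$ and $y\le r_*$ we obtain
\begin{equation}\label{eq:over}
\Pb_\xi(0<Y\le y)\ll\sum_{k<m}H(2^{-k})\,2^ky\ll yr_*^{\theta-1}.
\end{equation}
We claim that
\begin{equation}\label{eq:crit}
\sup_{\xi\in\X}\E_\xi[Y^{-\theta};Y>0]\ge1.
\end{equation}
Suppose not. By \eqref{eq:over}, the supremum remains a number $q<1$ when
$\theta$ is replaced by some $\theta'\in(\theta,1)$. Define $M'$ like $M$ with
the exponent $\theta'$. For $r\le r_*$,
\[
H(r)\le\sup_{\xi\in\X}\E_\xi[H(r/Y);Y>0]\le qM'(r)r^{\theta'}.
\]
So $M'$ is bounded, which contradicts \eqref{eq:theta}. This proves
\eqref{eq:crit}.

Lemma \ref{lem:basic}(c) gives $\Pb_\xi(Y=0)\gg1$, so \eqref{eq:crit} forces
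$\theta>0$. Splitting \eqref{eq:crit} at $Y=\eta r_*$ and using
\eqref{eq:over}, we find
\[
1\le(\eta r_*)^{-\theta}H(r_*)+C\eta^{1-\theta}.
\]
A small fixed $\eta$ gives $H(r)\gg r^\theta$ for $r\le1$. Then \eqref{eq:Hh}
with small $\e$ gives $h(r)\gg r^\theta$. We have shown that for every state,
with $\delta=\delta(\xi)$,
\begin{equation}\label{eq:two}
\Pb_\xi(\Delta\le r)\asymp(r/\delta)^\theta\qquad(0<r\le\delta).
\end{equation}

\begin{proof}[Proof of the bounds in Proposition \ref{prop:onepoint}]
By \eqref{eq:two} there is a constant $K$ such that the clearance visits
$[r,Kr]$ with probability at least $(r/\delta)^\theta$. Applying Lemma
\ref{lem:basic}(b) at the first visit gives
\begin{equation}\label{eq:stay}
\Pb_\xi(B(0,r)\text{ is available at time }Tr^{-\g})\gg_T(r/\delta)^\theta.
\end{equation}
This proves both lower bounds.

Let $E_r$ be the event that the first accepted ball to meet $B(0,r)$ has its
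closure in $B(0,r)\setminus\{0\}$. By \eqref{eq:mecke},
$\Pb_\xi(E_r)=c_0L_\xi(r)$ for a constant $c_0>0$. Since
$E_r\subset\{\Delta\le r\}$, the upper bound for $L_\xi$ follows from
\eqref{eq:two}. Finally,
\[
p_\xi(r^{-\g})\le\Pb_\xi(\Delta\le r)+\Pb_\xi(\delta_{r^{-\g}}\ge r)
\le\Pb_\xi(\Delta\le r)+L_\xi(r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $\rho=2^{-m/\g}$, and let $A$ be the property that $B(0,\rho)$ is a cell at
time $2^m$. For large $m$ it depends only on $U_{2^m}\cap B(0,5\rho)$, and it
implies $\Delta\le2\rho$. Lemma \ref{lem:cell} and \eqref{eq:stay} give
$\Pb_{\xi^\circ}(A)\gg\rho^\theta$. By Lemma \ref{lem:compare} with a small
fixed $\e$, the event $Z_\rho=\Sh_m\cap A^\circ$ has probability
$\gg\rho^\theta$ for all large $m$. It depends only on the stated trials, and
\eqref{eq:shield} gives the remaining property.
\end{proof}

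We shall need a sharper form of Lemma \ref{lem:basic}(a). A ball that lowers the
clearance arrives while the origin is uncovered. So for $y<\delta=\delta(\xi)$
and $y\le t^{-1/\g}$,
\begin{equation}\label{eq:surface}
\Pb_\xi(\Delta_t\le y)\ll\int_0^tp_\xi(u/2)\int_0^\infty
y(r+y)^{d-1}r^{\alpha-1}e^{-ur^\g/2}\,dr\,du
\ll\delta^{-\theta}y\,t^{(1-\theta)/\g}.
\end{equation}
Here the inner integral is $O(yu^{1/\g-1})$, and
$p_\xi(u/2)\ll\delta^{-\theta}u^{-\theta/\g}$ for all $u>0$.

\subsection{Convergence}

Let $\sigma_r$ be the first time at which $B(0,r)$ is unavailable. Let $A_r$
denote either $E_r$ or, for a fixed $T>0$, the event
\begin{equation}\label{eq:AT}
\{\delta_{\sigma_r+Tr^{-\g}}>0\}.
\end{equation}
Each of these families is compatible with scaling and satisfies
$A_r\subset\{\Delta\le r\}$. The event $A_r$ depends only on the path
$(U_{\sigma_r+t}\cap B(0,r))_{t\ge0}$. By the previous subsection and Lemma
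\ref{lem:basic}(b),
\begin{equation}\label{eq:f}
f(\xi,r):=r^{-\theta}\Pb_\xi(A_r)\asymp\delta(\xi)^{-\theta}
\qquad(0<r\le\delta(\xi)).
\end{equation}
Constants in \eqref{eq:f} and in the next lemma may depend on $T$.

\begin{lem}\label{lem:converge}
For each state of positive clearance, $f(\xi,r)$ converges as $r\to0$.
\end{lem}

\begin{proof}
Fix $q\in[1/2,1]$; all estimates will be uniform in $q$. The ratio
$\Psi(\xi,r)=f(\xi,qr)/f(\xi,r)$ is bounded, and is unchanged when $\xi$ and
$r$ are scaled together. For $\rho\ge1$ let $\omega(\rho)$ be its oscillation
over all pairs with $\delta(\xi)/r\ge\rho$. Put $b=(1-\theta)/2$. We claim that
there is $y_0>0$ such that
\begin{equation}\label{eq:osc}
\omega(2/r)\le(1-c)\,\omega(y/r)+Cy^b\qquad(0<r<y\le y_0).
\end{equation}

Using Lemma \ref{lem:compare}, fix $w$ and $J$ so that
$\Pb(\Sh_\infty\cap A_u^\circ)\gg u^\theta$ for $u<w/2$. Choose $m$ with
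$2^m\le y^{-\g/2}<2^{m+1}$, and put $t=1+2^m$. If $y_0$ is small, then $m\ge J$
and $y<w/2$. For $u\in\{r,qr\}$ set
\[
g(u)=u^{-\theta}\Pb(\Sh_m\cap A_u^\circ)\gg1.
\]

Let $\delta=\delta(\xi)\ge2$. Let $V\in\F_t$ be the event that $B(0,1)$ is a
cell at time $1$ and that the later trials, shifted back by one unit of time,
satisfy $\Sh_m$. The first of these conditions has probability
$\pi_\xi\asymp\delta^{-\theta}$, by Lemma \ref{lem:cell}, \eqref{eq:stay} and
\eqref{eq:two}. For a state in $\CC$, the events $A_u$ and $A_u^\circ$ coincide
on $\Sh_\infty$ by \eqref{eq:shield}. By \eqref{eq:rare}, \eqref{eq:Gj} and
scaling, each of them meets $\Sh_m\setminus\Sh_\infty$ with probability
$O(u^\theta y^b)$. Therefore
\begin{equation}\label{eq:onV}
u^{-\theta}\Pb_\xi(A_u\cap V)=\pi_\xi\,g(u)+O(\delta^{-\theta}y^b).
\end{equation}

If $A_u$ occurs and $\delta_t\le y$, then $\Delta_t\le y$. Moreover
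$\Pb_\xi(A_u\mid\F_t)\ll(u/\Delta_t)^\theta$, and \eqref{eq:surface} gives
$\E_\xi[\Delta_t^{-\theta};\Delta_t\le y]\ll\delta^{-\theta}y^b$. By the Markov
property, every $F\in\F_t$ therefore satisfies
\begin{equation}\label{eq:offV}
u^{-\theta}\Pb_\xi(A_u\cap F)=\E_\xi[f(\xi_t,u);F,\ \delta_t>y]
+O(\delta^{-\theta}y^b).
\end{equation}

Let $m_-$ and $m_+$ be the infimum and supremum of $\Psi(\cdot,r)$ over the
states of clearance at least $y$, so that $m_+-m_-=\omega(y/r)$. Taking $F$ to
be the whole space in \eqref{eq:offV} gives
\[
m_--Cy^b\le\Psi(\xi,r)\le m_++Cy^b.
\]
Taking $F=V^c$ and adding \eqref{eq:onV} gives
\begin{align*}
f(\xi,qr)-m_-f(\xi,r)&\ge\pi_\xi\big(g(qr)-m_-g(r)\big)-C\delta^{-\theta}y^b,\\
m_+f(\xi,r)-f(\xi,qr)&\ge\pi_\xi\big(m_+g(r)-g(qr)\big)-C\delta^{-\theta}y^b.
\end{align*}
The two brackets on the right do not depend on $\xi$, and their sum is
$g(r)\,\omega(y/r)$. So one of them is $\gg\omega(y/r)$. Dividing the
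corresponding inequality by $f(\xi,r)\asymp\pi_\xi$ proves \eqref{eq:osc}.

For large $\rho$, take $y=2\exp(-\sqrt{\log\rho})$ and iterate \eqref{eq:osc}
$\lceil\sqrt{\log\rho}\rceil-1$ times. This gives
\[
\omega(\rho)\ll\exp(-c\sqrt{\log\rho}).
\]
Now fix $\xi$. The numbers $\Psi(\xi,q^nr)$, $n\ge0$, lie in a closed interval
of length $\omega(\delta(\xi)/r)$. By \eqref{eq:f} their partial products are
bounded away from $0$ and $\infty$, so this interval contains $1$. Hence
\[
f(\xi,qr)/f(\xi,r)=1+O\Big(\exp\big(-c\sqrt{\log(\delta(\xi)/r)}\big)\Big)
\]
uniformly in $q\in[1/2,1]$. The error is summable over $r=2^{-k}$, and the
lemma follows.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:onepoint}]
The choice $A_r=E_r$ gives the convergence of $r^{-\theta}L_\xi(r)$. For
$p_\xi$, take $A_r$ as in \eqref{eq:AT}, with $t=Tr^{-\g}$, and let $\e>0$. By
\eqref{eq:avail}, $\Pb_\xi(\sigma_r>\e t)\le p_\xi(\e t/2)e^{-\e T/2}$. Hence
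\[
\Pb_\xi(A_r)\le p_\xi(t),\qquad
p_\xi((1+\e)t)\le\Pb_\xi(A_r)+p_\xi(\e t/2)e^{-\e T/2}.
\]
With $z=\theta/\g$, Lemma \ref{lem:converge} gives
\[
(1+\e)^{-z}\limsup_{t\to\infty}t^zp_\xi(t)\le
\liminf_{t\to\infty}t^zp_\xi(t)+C\delta(\xi)^{-\theta}\e^{-z}e^{-\e T/2},
\]
where $C$ does not depend on $T$. Let $T\to\infty$ and then $\e\to0$.
\end{proof}

\section{The Apollonian limit}\label{sec:limit}

From now on $d=2$ and $\alpha\ge1$. Put $W=B(0,200)$ and $\hat r=\min(r,1)$.

\subsection{Greedy families}

We allow an open half-plane as a disc of radius $\infty$. An \emph{interstice}
is the bounded open curvilinear triangle between three mutually tangent discs.
If these have curvatures $a,b,c$, then by Descartes' formula the inscribed disc
has curvature
\begin{equation}\label{eq:descartes}
a+b+c+2\sqrt{ab+bc+ca}.
\end{equation}
This lies strictly between $\max(a,b,c)$ and $7\max(a,b,c)$. It also follows
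that each curvature in the Apollonian packing of the interstice is increasing,
and homogeneous of degree one, in $(a,b,c)$.

\begin{lem}\label{lem:three}
Let $B$ be a bounded disc that avoids a finite family of disjoint discs. Suppose
that no larger disc close to $B$ avoids the family. Then $B$ is tangent to three
members of the family, or to two parallel half-planes. In particular, a largest
disc in an interstice is the inscribed one.
\end{lem}

\begin{proof}
If there is at most one contact, or there are exactly two and they are not
antipodal, we can move the center away from all contacts and enlarge $B$.

Suppose that there are exactly two contacts, that they are antipodal, and that
one of the two members is bounded. The diameter joining the contacts is then the
unique shortest segment between these members. Arbitrarily close to the center
there are points off this diameter that are equidistant from the two members.
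They are the centers of larger discs that avoid the family.
\end{proof}

\begin{defn}
A \emph{greedy family} is a finite sequence of disjoint discs $B_1,\ldots,B_n$
whose closures meet $\overline W$, with radii $r_i$ such that
\begin{enumerate}
\item $\hat r_1\ge\hat r_2\ge\cdots\ge\hat r_n$;
\item if $r_i<1$, then every disc in $W$ of radius greater than $r_i$ meets one
of $B_1,\ldots,B_{i-1}$.
\end{enumerate}
\end{defn}

The discs of radius at least $1$ are arbitrary, and a disc that crosses
$\partial W$ need not touch anything. The following bound is nevertheless
uniform. It is proved in Section \ref{sec:greedy}.

\begin{prop}\label{prop:greedy}
For each $s>S$ there is $C_s$ such that every greedy family satisfies
$\sum_i\hat r_i^{\,s}\le C_s$.
\end{prop}

\subsection{Orderly trials}

Write $\ell(t)=\min(t^{-1/\g},1)$. For $\lambda\ge4$ and $0<\e<1$, say that the
trials are \emph{$(\lambda,\e)$-orderly} if the following hold.
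\begin{enumerate}
\item[(O1)] For each $t\in[1,\lambda^\g]$, every disc of radius $(1+\e)\ell(t)$
in $B(0,300)$ contains a trial with time in $(\lambda^{-\g},t)$.
\item[(O2)] Every trial that meets $W$ and has time $t\le\lambda^\g$ has radius
at least $\ell(t)/(1+\e)$.
\end{enumerate}

For fixed $\lambda$ and $\e$, this has probability tending to $1$ as
$\alpha\to\infty$. For (O1), choose a finite family of test discs, independent
of $\alpha$ and with radii at most $2$, such that each disc in $B(0,300)$ of
radius $(1+\e)\rho$, $1/\lambda\le\rho\le1$, contains a test disc of radius at
least $(1+\e/2)\rho$. It suffices that each test disc, of radius $u$ say,
contain a trial with time in $(\lambda^{-\g},((1+\e/2)/u)^\g)$. For a given test
disc this fails with probability at most $\exp(1-(1+\e/2)^\g)$.

For (O2), the discs of radius less than $u\le1$ that meet $W$ have
$\mu$-measure $O(\alpha^2u^\alpha)$. So the expected number of violations is
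\begin{equation}\label{eq:O2}
\ll\alpha^2(1+\e)^{-\alpha}\int_0^{\lambda^\g}\ell(t)^\alpha\,dt
\ll\alpha^3\lambda^2(1+\e)^{-\alpha}.
\end{equation}

Orderly trials have two consequences, whatever the initial state. First,
\begin{equation}\label{eq:full}
\text{just before time $t\in[1,\lambda^\g]$, no available disc of radius
$\ge(1+\e)\ell(t)$ meets $W$.}
\end{equation}
Second, if a disc of radius $r$ that meets $W$ is accepted at time
$t\le\lambda^\g$, then
\begin{equation}\label{eq:size}
(1+\e)^{-1}\le\hat r/\ell(t)\le1+\e.
\end{equation}
In particular these discs have radius at least $1/(2\lambda)$, and there are
$O(\lambda^2)$ of them.

\subsection{The upper bound}

We prove that $\limsup_{\alpha\to\infty}D\le S$. Take $\Omega=\R^2$. Fix $s>S$,
an integer $\lambda\ge4$, and $\eta>0$.

There is $\e>0$, independent of $\alpha$, with the following property. If the
initial state is $(\R^2,R)$ with $R\ge2$ and the trials are
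$(\lambda,\e)$-orderly, then the discs that meet $W$ and are accepted by time
$\lambda^\g$ satisfy
\begin{equation}\label{eq:robust}
\sum\hat r^{\,s}\le C_s+1.
\end{equation}
Otherwise take counterexamples with $\e\to0$, and list their discs in order of
arrival. Along a subsequence the lists have constant length and converge to a
list of disjoint discs, possibly including half-planes. By \eqref{eq:size} and
\eqref{eq:full} the limit is a greedy family. This contradicts Proposition
\ref{prop:greedy}.

Consider the $\lambda$-adic subsquares of the unit square. A square of side
$\lambda^{-k}$, $k\ge1$, is \emph{good} if the trials become
$(\lambda,\e)$-orderly when we move its center to the origin and scale lengths
by $\lambda^k$. Work in these units. By \eqref{eq:full} at time $\lambda^\g$,
each point of $\Res$ in a good square lies within $2/\lambda$ of the boundary of
a disc counted in \eqref{eq:robust}. Each such disc accounts for
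$O(\lambda\hat r)$ subsquares of the next level. Since $\lambda\hat r\ge1/2$ and
$s>1$, we have $\lambda\hat r\ll_s(\lambda\hat r)^s$. Hence
\begin{equation}\label{eq:children}
\text{a good square has at most $C_s'\lambda^s$ children that meet $\Res$,}
\end{equation}
where $C_s'\ge1$ does not depend on $\lambda$.

Fix a nested sequence of squares of levels $1,\ldots,n$. Let $X_1$ and $X_2$ be
the numbers of levels at which (O1) and (O2) fail. We claim that for each fixed
$u>0$ and all large $\alpha$, uniformly in $n$,
\begin{equation}\label{eq:mgf}
\E e^{uX_1}\le e^n,\qquad\E e^{uX_2}\le e^n.
\end{equation}
At level $k$, condition (O1) involves only times in
$(\lambda^{(k-1)\g},\lambda^{(k+1)\g})$. So the even levels are independent, as
are the odd levels. The first bound follows by the Cauchy--Schwarz inequality.

For the second, let $\nu(B,t)$ be the number of levels at which the trial
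$(B,t)$ would violate (O2). The exponential formula for Poisson processes gives
\[
\log\E e^{uX_2}\le\int(e^{u\nu}-1)\,d\mu\,dt.
\]
Suppose that the first and last such levels are $k$ and $k+m$, so that
$\nu\le m+1$. In the units of level $k$, the trial meets $W$, has radius less
than $\lambda^{-m}$, and has time at most $\lambda^\g$. Such trials have measure
$O(\alpha^2\lambda^{2-(m-1)\alpha})$. Using \eqref{eq:O2} instead when $m\le1$,
we bound the integral by
\[
Cn\Big(e^{2u}\alpha^3\lambda^2(1+\e)^{-\alpha}
+\sum_{m\ge2}e^{u(m+1)}\alpha^2\lambda^{2-(m-1)\alpha}\Big).
\]
This is at most $n$ for large $\alpha$, which proves \eqref{eq:mgf}.

Choose $u$ so that $e^{1-u\eta}\le(2\lambda^2)^{-1}$. Then
$\Pb(X_1+X_2>2\eta n)\le2(2\lambda^2)^{-n}$. There are $\lambda^{2n}$ squares of
level $n$. By the Borel--Cantelli lemma, almost surely for all large $n$, none
of them has more than $2\eta n$ ancestors of positive level that are not good.

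Give unit mass to each square of level $1$ that meets $\Res$. Divide the mass of
each square equally among its children that meet $\Res$. By
\eqref{eq:children}, each square of level $n$ that meets $\Res$ receives mass at
least $(C_s'\lambda^s)^{-n}\lambda^{-4\eta n}$. So there are at most
$\lambda^2(C_s'\lambda^{s+4\eta})^n$ such squares. By Theorem \ref{thm:main},
for all large $\alpha$,
\[
D\le s+4\eta+\frac{\log C_s'}{\log\lambda}.
\]
Let $\lambda\to\infty$, $\eta\to0$ and $s\downarrow S$.

\subsection{The lower bound}

We prove that $\liminf_{\alpha\to\infty}D\ge S$. Again $\Omega=\R^2$. Fix
$1<s<S$.

By Theorem \ref{thm:boyd} there are arbitrarily large $K$ such that the
Apollonian packing between three unit discs has at least $K^s$ curvatures in
$[K,2K]$. Fix such a $K>100$. In any interstice whose bounding radii lie in
$[1,50]$, the corresponding discs have curvatures in $[K/50,2K]$.

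For each such disc $B_1$, inscribe $B_2$ in one of the three interstices created
by $B_1$. Then inscribe $B_3$ in an interstice created by $B_2$ that borders
both $B_1$ and $B_2$. By \eqref{eq:descartes}, the three discs are mutually
tangent, their radii decrease, the largest is less than $49$ times the smallest,
and the smallest lies in $[1/(98K),50/K]$. We call these the \emph{marked
triples}.

An \emph{$\e$-triangle of size $u$} at a given time consists of three accepted
discs with the following properties. Their radii lie in $[u,50u]$ and the
smallest equals $u$. Their mutual distances are at most $\e u$. The closed
triangle spanned by their centers, called the \emph{frame}, meets no other disc
accepted so far.

\begin{lem}\label{lem:reproduce}
There is $\e>0$, depending only on $K$, such that the following holds. Start
from a packing of the plane that contains an $\e$-triangle of size $1$ whose
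frame $\mathcal T$ contains the origin. Let the cutoff be at least $2$ and the
trials be $(100K,\e^2)$-orderly. Then the new discs form at least $K^s$
$\e$-triangles inside $\mathcal T$, with distinct largest discs and with sizes
in $[1/(100K),51/K]$.
\end{lem}

\begin{proof}
Put $\lambda=100K$ and take a sequence of counterexamples with $\e\to0$. Along a
subsequence the three given discs converge to mutually tangent discs, which
bound an interstice $I\subset W$. We may also assume that the new discs that
meet $W$ and are accepted by time $\lambda^\g$ converge. Each limit disc either
lies in $I$ or has closure disjoint from the limit frame. In the first case its
radius is less than $1$ and its closure is interior to the limit frame.

Every limit disc in $I$ is a largest disc in the part of $I$ left by its
predecessors. Indeed, a larger one could be shrunk slightly, and would then be
available in the approximating processes, contrary to \eqref{eq:full} and
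\eqref{eq:size}. By Lemma \ref{lem:three} and induction, each limit disc in $I$
is inscribed in an interstice left by its predecessors. By \eqref{eq:full} at
time $\lambda^\g$, every disc of the Apollonian packing of $I$ with radius
greater than $1/\lambda$ occurs. In particular all the marked triples occur.

It remains to estimate the gaps. Let $B(x,r)$ approximate one of the limit discs
in $I$. Let $g_1,g_2,g_3\to0$ be its distances from the three discs that bound
its interstice in the limit. Let $\nu_i$ be the gradient at $x$ of the distance
to the $i$-th of them. In the limit, the $\nu_i$ lie in no closed half-plane
through the origin. So there is a bounded vector $v$ with $\nu_1\cdot v=-1$ and
$\nu_2\cdot v=\nu_3\cdot v\ge c$, where $0<c\le1$ is fixed along the sequence.

The distance to a disc is a convex function. Hence
$B(x+g_1v/2,\,r+cg_1/2)$ avoids the three discs. It is close to $B(x,r)$, so it
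also avoids all other earlier discs. It was thus available just before $B(x,r)$
arrived. By \eqref{eq:full} and \eqref{eq:size},
\[
r+cg_1/2\le(1+\e^2)^2r.
\]
So $g_1=O(\e^2)$ along the sequence, and likewise for $g_2$ and $g_3$.

Far along the sequence, each marked triple is therefore approximated by three
discs with gaps at most $\e/(100K)$. When the last of them arrives, no other
disc meets their frame, because in the limit all other discs present lie outside
their interstice. So they form an $\e$-triangle of the required kind. This is a
contradiction.
\end{proof}

Fix this $\e$, and take $\alpha$ so large that the trials are
$(100K,\e^2)$-orderly with probability at least $1/2$. With positive probability
there is at time $1$ an $\e$-triangle in the unit square with size in
$[1/100,1/10]$. Take one such triangle as generation $0$.

We select the children of an $\e$-triangle of size $u$ as follows. Consider, as
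they form, the $\e$-triangles made of later discs in its frame, with sizes in
$[u/(100K),51u/K]$. Break ties in any fixed way. Select each one whose frame is
disjoint from the frames already selected. Children are thus selected at
stopping times.

Each selected frame has diameter $O(u/K)$. It therefore meets the frames of only
$O(1)$ of the triangles in Lemma \ref{lem:reproduce}, since their largest discs
are disjoint and have radius $\asymp u/K$. By the strong Markov property and
scaling, the conditional mean number of children is at least $cK^s$, with $c$
absolute.

The frames in generation $n$ are pairwise disjoint. Each contains the center of
an accepted disc of radius at least $(100K)^{-n}/100$. Hence
\[
\E N\big((100K)^{-n}/100\big)\gg_{\alpha,K}(cK^s)^n.
\]
Theorem \ref{thm:main} gives $D\ge\log(cK^s)/\log(100K)$ for all large $\alpha$.
Let $K\to\infty$ and $s\uparrow S$. This completes the proof of Theorem
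\ref{thm:limit}, given Proposition \ref{prop:greedy}.

\section{Proof of the bound for greedy families}\label{sec:greedy}

Fix $s>S$, and recall that $S>1$.

\subsection{A single interstice}

\begin{lem}\label{lem:interstice}
Let $I$ be an interstice with bounding curvatures $a\le b\le c$. The radii in its
Apollonian packing satisfy
\[
\sum r^s\ll_s\min(1/b,\operatorname{diam}I)^s.
\]
\end{lem}

\begin{proof}
Put $\rho=(ab+bc+ca)^{-1/2}$, so that $\rho\le1/b$ and
$c\ge1/(\sqrt3\rho)$. The three points of tangency form a non-obtuse triangle of
circumradius $\rho$. Hence $\rho\le\operatorname{diam}I$.

Let $c=c_0<c_1<\cdots$ be the curvatures of the chain of discs tangent to both of
the first two bounding discs. By \eqref{eq:descartes},
$c_{n+1}-c_n\ge2/\rho$. So $c_n\gg(n+1)/\rho$.

Removing the chain leaves interstices with curvatures $(a,c_n,c_{n+1})$ and
$(b,c_n,c_{n+1})$. By monotonicity, each contributes no more than an interstice
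with curvatures $(0,c_n,c_n)$. By Theorem \ref{thm:boyd} this contribution is
$O_s(c_n^{-s})$. The total is $\ll_s\sum_nc_n^{-s}\ll_s\rho^s$.
\end{proof}

\subsection{Exposed discs}

Fix a greedy family. For $k\ge0$ let $\PP_k$ be the initial segment formed by the
members of radius at least $2^{-k}$. Then $|\PP_0|\ll1$. We consider only initial
segments that contain $\PP_0$.

A \emph{hole} of an initial segment is a component of the complement of the
closures of its members in the Riemann sphere. A hole is \emph{sealed} if it is
an interstice contained in $W$. By Lemma \ref{lem:three}, the next member to be
placed in a sealed hole is its inscribed disc. It divides the hole into three
sealed holes. So all members that later lie in a sealed hole belong to its
Apollonian packing.

Call a member of $\PP_k$ \emph{exposed at stage $k$} if it borders a hole of
$\PP_k$ that is not sealed. A member of $\PP_k$ that is not exposed at stage $k$
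is not exposed at any later stage.

\begin{lem}\label{lem:exposed}
At stage $k$ there are $O(2^k)$ exposed members.
\end{lem}

\begin{proof}
We may assume that $|\PP_k|\ge4$. By an area bound, only $O(2^k)$ members of
$\PP_k$ have closures that meet $\partial W$. There are at most two half-planes,
and only $O(2^k)$ members of $\PP_k$ inside $W$ are tangent to them. By Lemma
\ref{lem:three}, all but $O(2^k)$ members of $\PP_k$ are therefore tangent to at
least three earlier members.

Thus the tangency graph of $\PP_k$, embedded in the sphere, is a simple graph
with at least $3|\PP_k|-O(2^k)$ edges. By Euler's formula it can be completed to
a triangulation by adding $O(2^k)$ edges. All but $O(2^k)$ faces of the
triangulation have three original edges. Each such face corresponds to a hole
bounded by three mutually tangent members.

If one of these holes is not sealed, then it either meets $\partial W$ or lies
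outside $\overline W$. The closed members cut $\partial W$ into $O(2^k)$ arcs, so
there are $O(2^k)$ holes of the first kind. A hole of the second kind borders
only members whose closures meet $\partial W$. Hence all but $O(2^k)$ members
are surrounded by sealed holes.
\end{proof}

\subsection{Proof of Proposition \ref{prop:greedy}}

Call a member \emph{regular} if it has radius less than $1$ and lies in a sealed
hole of its predecessors. Otherwise call it \emph{irregular}.

Let $B\in\PP_{k+1}\setminus\PP_k$ be irregular, with center $x$. There are
$O(2^k)$ such discs with $B(x,2^{1-k})\not\subset W$. For the others, apply the
second condition on a greedy family to the first member after $\PP_k$. It shows
that the member of $\PP_k$ nearest to $x$ is within distance $2^{1-k}$. That
member borders the hole of $\PP_k$ containing $x$. This hole is not sealed,
because $B$ is irregular. So the nearest member is exposed at stage $k$.

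By an area bound, an exposed member of radius $r$ accounts for $O(2^k\hat r)$
discs $B$. For $j\le k$, a member of $\PP_j\setminus\PP_{j-1}$ that is exposed at
stage $k$ was already exposed at stage $j$. So Lemma \ref{lem:exposed} gives
\[
\sum_{\text{exposed at stage }k}\hat r\ll1+\sum_{j=1}^k2^j\,2^{-j}=k+1.
\]
Hence $\PP_{k+1}\setminus\PP_k$ has $O((k+1)2^k)$ irregular members, and
\begin{equation}\label{eq:irregular}
\sum_{\text{irregular}}\hat r^{\,s}\ll1+\sum_{k\ge0}(k+1)2^{k(1-s)}\ll_s1.
\end{equation}

Among the sealed holes of all the initial segments, consider those that are
maximal under inclusion. They are pairwise disjoint, and every regular member
lies in one of them. Their bounding members are irregular. Indeed, a hole that
borders a regular member lies strictly inside the sealed hole in which that
member was placed.

Charge each maximal sealed hole to the tangency between its two largest bounding
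members, of radii $r$ and $r'$. Each tangency is charged at most twice. The hole
lies in $W$, so by Lemma \ref{lem:interstice} its members contribute
$O_s(\min(\hat r,\hat r')^s)$ to the sum.

By planarity, the first $j$ irregular members have at most $3j$ tangencies among
them. Partial summation therefore gives
\[
\sum_{\text{regular}}r^s
\ll_s\sum_{\substack{\text{tangent pairs of}\\\text{irregular members}}}
\min(\hat r,\hat r')^s
\le3\sum_{\text{irregular}}\hat r^{\,s}.
\]
Together with \eqref{eq:irregular}, this proves the proposition. \qed

\end{document}
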